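\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\vc}{\mathrm{vc}}

\title{NP-Hardness of Minimizing Arithmetic Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that it is $\NP$-hard to compute the size of the smallest arithmetic circuit for a polynomial given by its list of coefficients. The circuits may have any depth and degree, and may use arbitrary constants and cancellations. As far as we know, hardness was previously established only for restricted circuits or for several outputs.

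Under randomized reductions, hardness holds already for bilinear forms, and it holds for border complexity as well. We also show that minimizing the number of additions in a polynomial size circuit is $\NP$-hard for univariate polynomials, and for multilinear polynomials given by all $2^k$ of their coefficients.

The proofs use the dimension comparison by which Kumar and Volk \cite{KV20} found equations for small linear circuits. It gives an equation that vanishes on every instance for which cancellations are useful. Away from its zeros, a small circuit must contain a solution to a tree reconstruction problem from phylogenetics.

Finally, a linear version of the same count gives a deterministic reduction for polynomials of degree six. It works over every field, and rules out a polynomial time approximation scheme unless $\mathsf{P}=\NP$.
\end{abstract}

\section{Introduction}

\subsection{Circuit minimization in algebraic complexity theory}

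In the \emph{minimum arithmetic circuit size problem} we are given the coefficients of a polynomial $f$ and an integer $s$, and we must decide whether $f$ has an arithmetic circuit of size at most $s$. It is the algebraic counterpart of the Boolean minimum circuit size problem \cite{KC00}, whose multi-output and partial versions were shown to be $\NP$-hard in \cite{ILO20,Hir22}.

On the algebraic side, $\NP$-hardness is known for several restricted models. These include set-multilinear circuits of depth three, which correspond to tensor rank \cite{Has90}, sums of powers of linear forms \cite{Shi16}, and sparse polynomials in linearly independent linear forms \cite{BDSS24}. Closest to our setting is the theorem of Boyar, Matthews and Peralta \cite{BMP13} that it is hard to minimize a linear circuit for a \emph{set} of linear forms. For general circuits and constant degree, Belova et al.\ \cite{BGKMS23} approximate the optimum within a constant factor in nondeterministic polynomial time.

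We know of no earlier hardness proof for a single polynomial and unrestricted circuits. The results above do not carry over directly, since the standard simulations between models, such as that of Baur and Strassen \cite{BS83}, lose constant factors that exceed the gaps in the reductions. What is needed is a lower bound for general circuits that is accurate to the last gate.

Kumar and Volk \cite{KV20} placed all small linear circuits in the image of a polynomial map with few variables, and compared the dimensions of two spaces of polynomials to find an equation for that image. They used the equation to certify that a matrix is hard. We use such an equation to certify that every small circuit for a given polynomial is free of cancellations. The existence of a small circuit then becomes a combinatorial question.

\subsection{Bilinear forms}

Unless we say otherwise, gates have fan-in two, wires carry scalars, and size is the number of gates. We write $L(f)$ for the circuit complexity of $f$ over $\C$ and $\underline{L}(f)\le L(f)$ for its border complexity. Definitions appear in Section~\ref{sec:notions}.

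\begin{theorem}\label{thm:bilinear}
There is a randomized polynomial time algorithm that maps a Boolean formula $\varphi$ to an integer $s$ and the coefficient list of a bilinear form $f$ with integer coefficients, such that:
\begin{enumerate}
\item If $\varphi$ is satisfiable, then $f$ always has a circuit of size at most $s$ with integer scalars.
\item If $\varphi$ is unsatisfiable, then $\underline{L}(f)>s$ with probability at least $9/10$.
\end{enumerate}
\end{theorem}

Thus computing either $L$ or $\underline{L}$ is $\NP$-hard under randomized reductions, and the same holds for circuits over $\Q$ or $\mathbb{R}$. The degree cannot be lowered, since a linear form in $k\ge2$ variables with non-zero coefficients has complexity exactly $k-1$.

\subsection{Polynomials in few variables}

The inputs that most resemble a truth table are polynomials in very few variables. In our instances of this kind, the number of operations is exponential in the number of variables. We prove hardness for the number of additions.

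\begin{theorem}\label{thm:few}
Fix $c\ge1$ and one of two formats: univariate polynomials of degree less than $N$, or multilinear polynomials in $\log_2N$ variables. There is a randomized polynomial time algorithm that maps a Boolean formula $\varphi$ to an integer $a$ and the $N$ integer coefficients of a polynomial $f$ in that format, such that:
\begin{enumerate}
\item If $\varphi$ is satisfiable, then $f$ always has a circuit with at most $N$ gates, at most $a$ of which are sum gates.
\item If $\varphi$ is unsatisfiable, then with probability at least $9/10$, $f$ is not even a limit of polynomials computed with at most $N^c$ gates, at most $a$ of which are sum gates.
\end{enumerate}
\end{theorem}

\subsection{Circuits without scalars}

Some authors allow no scalars on the wires, and charge a gate for each multiplication by a constant. We call such circuits \emph{plain}. The choice of convention does not affect Theorem~\ref{thm:few}, but the proof of Theorem~\ref{thm:bilinear} depends on it. Our last result covers both conventions and needs no randomness. In exchange, its degree is higher and it says nothing about border complexity.

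\begin{theorem}\label{thm:plain}
There is an $\varepsilon>0$ such that, over every field, it is $\NP$-hard to approximate within a factor $1+\varepsilon$ the circuit complexity of a multilinear polynomial of degree six with coefficients in $\{0,1\}$. This holds both for circuits with scalars and for plain circuits.
\end{theorem}

We do not prove hardness of the \emph{total} number of gates for the formats of Theorem~\ref{thm:few}, and we leave this as an open problem.

Several ingredients are classical. That each addition contributes at most one parameter goes back to Belaga and Motzkin, and the substitution method is due to Pan; see \cite{Pan66,BCS97}. Strassen \cite{Str74} used equations for the polynomials computed by a fixed circuit to prove lower bounds. Sets with distinct pairwise sums are a standard tool for monotone circuits, in the tradition of Schnorr \cite{Sch76}. The correspondence between vanishing minors and vertex separators is familiar from graphical models \cite{STD10}. Section~\ref{sec:plain} draws on rank bounds for additions in the style of \cite{KK77}, and on the reduction from vertex cover to addition chains in \cite{DLS81}.

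\subsection{Some basic notions}\label{sec:notions}

A \emph{circuit} is a sequence of gates, the last of which is the output. Each gate has two children $u,v$, which are earlier gates or leaves, and a leaf is a variable or the constant $1$. A \emph{sum gate} computes $\lambda u+\lambda'v$ and a \emph{product gate} computes $\lambda uv$, where $\lambda,\lambda'$ are scalars. The minimum number of gates in a circuit for $f$ is $L(f)$.

Erasing the scalars leaves a \emph{skeleton}. The polynomials computed by a skeleton $C$ with $s$ gates, under all choices of scalars, have degree at most $2^s$. Let $V_C$ be the Zariski closure of this set. Then $\underline{L}(f)$ is the minimum number of gates in a skeleton $C$ with $f\in V_C$. There are finitely many skeletons of each size, so a coefficientwise limit of circuits of bounded size lies in $V_C$ for the skeleton $C$ of one of them.

A \emph{quartet} $ab|cd$ consists of two disjoint pairs of elements of $[n]$. A tree in which the elements of $[n]$ are leaves \emph{displays} $ab|cd$ if the path between $a$ and $b$ shares no vertex with the path between $c$ and $d$. A set of quartets is \emph{compatible} if a single tree displays all of them.

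\begin{theorem}[Steel \cite{Ste92}]\label{thm:steel}
Deciding whether a set of quartets is compatible is $\NP$-complete.
\end{theorem}

Disjoint paths stay disjoint when we split a vertex, subdivide an edge, suppress a vertex of degree two, or add or delete an unused leaf. So a compatible set is displayed by a rooted binary tree with leaf set $[n]$, and enlarging $n$ does not affect compatibility.

\section{An Equation for Circuits with Few Additions}\label{sec:equation}

In this section we describe the instances used in Theorems~\ref{thm:bilinear} and~\ref{thm:few}, and construct an equation for those on which cancellations can help.

\subsection{The instances}

Fix quartets $a_rb_r|c_rd_r$ on $[n]$, for $r=1,\dots,m$, with $m\ge1$. By enlarging $n$ we may assume that $n$ is large and that at least $m+1$ elements occur in no quartet. Define a matrix with rows $0,\dots,m$ and columns $1,\dots,n$ by
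\[
A_{0,i}=\theta_i,\qquad
A_{r,i}=\begin{cases}
\alpha_r\theta_i & i\in\{a_r,b_r\},\\
\beta_r\theta_i & i\in\{c_r,d_r\},\\
\gamma_{r,i} & \text{otherwise,}
\end{cases}
\qquad (1\le r\le m).
\]
Let $\xi=(\theta,\alpha,\beta,\gamma)$ be the vector of parameters. Its length is
\[
\delta=n+m(n-2).
\]

\begin{definition}\label{def:separated}
Monomials $X_1,\dots,X_n,Y_0,\dots,Y_m$ are \emph{separated} if
\[
(Y_rX_i)(Y_{r'}X_{i'})=(Y_pX_j)(Y_{p'}X_{j'})
\]
implies that $\{r,r'\}=\{p,p'\}$ and $\{i,i'\}=\{j,j'\}$ as multisets.
\end{definition}

For example, distinct variables are separated. Fix separated monomials in at most $6n$ variables. The products $Y_rX_i$ are then distinct. Let $S$ be the set of these products, and say that $Y_rX_i$ lies in \emph{row} $r$ and \emph{column} $i$. Our instance is
\[
f_\xi=\sum_{r,i}A_{r,i}\,Y_rX_i .
\]

For any polynomial $g$, let $A(g)$ be the matrix of its coefficients on $S$, and put
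\[
\Delta_r^{ij}(g)=A(g)_{0,i}\,A(g)_{r,j}-A(g)_{0,j}\,A(g)_{r,i}.
\]
The \emph{relations} are the following functions of $g$: the coefficient of each monomial outside $S$, and the $2m$ minors $\Delta_r^{a_rb_r}$ and $\Delta_r^{c_rd_r}$. All of them vanish at $f_\xi$.

\begin{definition}
A skeleton $C$ is \emph{faithful} if every relation vanishes on all of $V_C$.
\end{definition}

An unfaithful skeleton may still compute $f_\xi$, if its scalars are tuned so that unwanted terms cancel. We show that with fewer than $\delta$ additions, this can only happen for special $\xi$.

\subsection{The dimension comparison}

We first need a parametrization with few variables.

\begin{lemma}\label{lem:map}
Let $C$ be a skeleton with at most $s$ gates, at most $\delta-1$ of which are sum gates. There is a polynomial map $P$ on $\C^\delta$, of degree at most $2^s$, such that $V_C$ is contained in the closure of the image of $P$.
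\end{lemma}

\begin{proof}
Let the $j$-th sum gate compute $u+\lambda_jv$, let each product gate compute $uv$, and multiply the output by $\lambda_0$. This defines $P(\lambda_0,\dots,\lambda_{\delta-1})$. The $k$-th gate has degree less than $2^k$ in the $\lambda_j$, which gives the degree bound.

Consider a choice of scalars for $C$ in which none is zero. Going through the gates in order, we can choose the $\lambda_j$ so that each gate of $C$ is a non-zero multiple of the corresponding normalized gate. So the polynomial computed lies in the image of $P$. Such choices are dense among all choices of scalars.
\end{proof}

The next proof follows the dimension comparison of \cite{KV20}, with one change. We adjoin a violated relation as an extra coordinate, and later divide it out.

\begin{lemma}\label{lem:equation}
For every $s\ge\delta$ there is a non-zero polynomial $Q(\xi)$ of degree $2^{O(s^2)}$ with the following property. Let $C$ be a skeleton with at most $s$ gates, at most $\delta-1$ of which are sum gates. If $Q(\xi)\ne0$ and $f_\xi\in V_C$, then $C$ is faithful.
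\end{lemma}

\begin{proof}
Fix an unfaithful skeleton $C$ within these bounds, and let $P$ be given by Lemma~\ref{lem:map}. Some relation $h$ does not vanish on $V_C$, so $h\circ P$ is a non-zero polynomial. Let $\pi(g)\in\C^\delta$ list the entries of $A(g)$ other than those in the positions $(r,b_r)$ and $(r,d_r)$. Then $(\pi\circ P,\,h\circ P)$ consists of $\delta+1$ polynomials in $\delta$ variables, each of degree at most $2^{s+1}$.

Put $E=(\delta+1)2^{s+1}$ and $D=E^\delta+1$. Let $W_1$ be the space of polynomials in $\delta+1$ variables with individual degrees less than $D$. Let $W_2$ be the space of polynomials in $\delta$ variables with individual degrees less than $ED$. Substituting $(\pi\circ P,\,h\circ P)$ is a linear map from $W_1$ to $W_2$, and
\[
\dim W_1=D^{\delta+1}>(ED)^\delta=\dim W_2 .
\]
So some non-zero $R\in W_1$ satisfies $R(\pi\circ P,\,h\circ P)=0$. Since $h\circ P\neq0$, this identity survives when we divide $R$ by the largest power of its last variable that divides it. We may therefore assume that $R(\cdot,0)$ is not the zero polynomial.

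By Lemma~\ref{lem:map}, $R(\pi(g),h(g))=0$ for all $g\in V_C$. As $h(f_\xi)=0$, the polynomial
\[
Q_C(\xi)=R(\pi(f_\xi),0)
\]
vanishes whenever $f_\xi\in V_C$. The coordinates of $\pi(f_\xi)$ are $\theta_i$, $\alpha_r\theta_{a_r}$, $\beta_r\theta_{c_r}$ and $\gamma_{r,i}$, which are algebraically independent. Hence $Q_C\ne0$. Its degree is at most $2(\delta+1)D=2^{O(s^2)}$.

There are $2^{O(s\log s)}$ skeletons with at most $s$ gates. Let $Q$ be the product of the $Q_C$ over the unfaithful ones that have at most $\delta-1$ sum gates.
\end{proof}

\begin{remark}
The equations in \cite{KV20} have polynomial degree, because their maps have far fewer inputs than outputs. We have just one output to spare, and the degree is exponential. This is enough here, since the bit length of a random non-root depends only on the logarithm of the degree.
\end{remark}

\section{From Faithful Circuits to Trees}\label{sec:trees}

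In this section we show that a faithful skeleton for $f_\xi$ contains a tree that displays all the quartets. We first convert the skeleton into a network, and then apply Menger's theorem.

\subsection{A network for a faithful skeleton}

A \emph{network} is a directed acyclic multigraph with distinguished vertices $\mathsf{x}_1,\dots,\mathsf{x}_n$ of in-degree zero and $\mathsf{y}_0,\dots,\mathsf{y}_m$ of out-degree zero. Given complex weights on the edges, the weight of a path is the product of its edge weights. The \emph{path matrix} has as its $(r,i)$ entry the total weight of all paths from $\mathsf{x}_i$ to $\mathsf{y}_r$.

\begin{lemma}\label{lem:network}
Let $C$ be a faithful skeleton, and suppose that $V_C$ contains a polynomial in which every monomial of $S$ occurs. There is a network whose path matrices, over all choices of weights, are exactly the matrices $A(g)$ of the polynomials $g$ computed by $C$.
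\end{lemma}

\begin{proof}
Delete the gates that do not feed the output. For a gate or leaf $u$, let $\supp(u)$ be the set of monomials that occur in $u$ when all scalars are $1$. Nothing cancels for this choice. So the support of a sum gate is the union of the supports of its children, and the support of a product gate is their product set. Any other choice of scalars produces a subset of these monomials. By our two assumptions, the support of the output is $S$.

Call a monomial $\nu$ a \emph{context} of $u$ if $\nu\cdot\supp(u)\subseteq S$. A context of a sum gate is a context of its children. If $\nu$ is a context of a product of $u$ and $v$, and $\rho\in\supp(v)$, then $\nu\rho$ is a context of $u$. The output has the context $1$, so every node has a context. Say that $u$ is \emph{wide} if $\nu\cdot\supp(u)$ meets at least two columns for some context $\nu$. Say that it is \emph{tall} if $\nu\cdot\supp(u)$ meets at least two rows for some context $\nu$.

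\medskip\noindent\emph{Labels.}
Let $u$ be wide, as witnessed by $\nu$. Let $\nu'$ be any context of $u$, and let $\mu\in\supp(u)$. Choose $\mu'\in\supp(u)$ so that $\nu\mu$ and $\nu\mu'$ lie in different columns. Since
\[
(\nu\mu)(\nu'\mu')=(\nu\mu')(\nu'\mu),
\]
Definition~\ref{def:separated} shows that $\nu\mu$ and $\nu'\mu$ lie in the same column. This column is thus independent of the context, and we call it the \emph{column of $\mu$ in $u$}.

It follows that every parent of a wide node $u$ is wide and inherits its labels. In a sum gate, $\mu$ has the same column as in $u$. In a product of $u$ and $v$, each $\mu\rho$ has the column of $\mu$ in $u$. In particular, the two children of a product gate cannot both be wide, since the column of $\mu\rho$ would then depend only on $\mu$ and also only on $\rho$. If neither child of a product gate is wide, then the gate is not wide, as one sees by changing $\mu$ and $\rho$ one at a time. The same statements hold for tall nodes and rows.

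Call a node an \emph{$x$-gate} if it is wide and not tall, a \emph{$y$-gate} if it is tall and not wide, \emph{mixed} if it is both, and \emph{thin} if it is neither. A thin node has a single monomial. The monomials of an $x$-gate have distinct columns, and those of a $y$-gate have distinct rows. The output is mixed. A product gate either has a thin child and the type of its other child, or is the mixed product of an $x$-gate and a $y$-gate.

\medskip\noindent\emph{The network.}
The vertices are the $\mathsf{x}_i$, the $\mathsf{y}_r$, the $x$-gates and the $y$-gates. There are three kinds of edges.
\begin{enumerate}
\item Let $g$ be an $x$-gate. For each child $u$ that is an $x$-gate, add $u\to g$. If $g$ is a sum gate, then for each thin child, whose monomial has column $i$ in $g$, add $\mathsf{x}_i\to g$.
\item Let $g$ be a $y$-gate. For each child $u$ that is a $y$-gate, add $g\to u$. If $g$ is a sum gate, then for each thin child, whose monomial has row $r$ in $g$, add $g\to\mathsf{y}_r$.
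\item Let $g$ be mixed. If $g$ is the product of an $x$-gate $u$ and a $y$-gate $v$, add $u\to v$. If $g$ is a sum gate, consider each child $u$ that is not mixed. Its monomials have a single row $r$ in $g$ if $u$ is not tall, and a single column $i$ in $g$ if $u$ is not wide. Add $u\to\mathsf{y}_r$ if $u$ is an $x$-gate, $\mathsf{x}_i\to u$ if $u$ is a $y$-gate, and $\mathsf{x}_i\to\mathsf{y}_r$ if $u$ is thin.
\end{enumerate}
This graph is acyclic, and every path from some $\mathsf{x}_i$ to some $\mathsf{y}_r$ uses exactly one edge of the third kind.

Each edge corresponds to its own scalar of $C$. Given a choice of scalars, let the weight of an edge be that scalar, multiplied by the coefficient of the thin child involved, if there is one. For an edge of the third kind, multiply also by the factor with which $g$ enters the output. This factor is a sum over the paths in $C$ from $g$ to the output, all of whose gates are mixed. Each path contributes the product of its scalars and of the coefficients of the thin children of its product gates.

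By induction, the coefficient in an $x$-gate $g$ of the monomial with column $i$ is the total weight of the paths from $\mathsf{x}_i$ to $g$. The symmetric statement holds for $y$-gates. Mixed gates pass on row and column labels unchanged. Summing over the edges of the third kind, we see that the coefficient matrix of the output is the path matrix.

Conversely, the extra factors in the weights involve only scalars that correspond to no edge, and they are positive when those scalars are $1$. So every assignment of weights arises in this way.
\end{proof}

\subsection{Extracting the tree}

\begin{lemma}\label{lem:tree}
Suppose that all coordinates of $\xi$ are non-zero, and that $\alpha_r\ne\beta_r$ for all $r$. If $f_\xi\in V_C$ for a faithful skeleton $C$, then the quartets are compatible.
\end{lemma}

\begin{proof}
Take the network from Lemma~\ref{lem:network}. Any polynomial that vanishes on all of its path matrices also vanishes at $A(f_\xi)$. Since $\theta_i\neq0$, there is a path from each $\mathsf{x}_i$ to $\mathsf{y}_0$.

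At every vertex other than $\mathsf{y}_0$ from which $\mathsf{y}_0$ is reachable, choose one outgoing edge that leads to a vertex from which $\mathsf{y}_0$ is reachable. Following these edges from $\mathsf{x}_1,\dots,\mathsf{x}_n$ gives a tree $T$ rooted at $\mathsf{y}_0$, in which the $\mathsf{x}_i$ are leaves. We show that $T$ displays the $r$-th quartet, which we write as $ab|cd$.

There cannot be two vertex-disjoint paths from $\{\mathsf{x}_a,\mathsf{x}_b\}$ to $\{\mathsf{y}_0,\mathsf{y}_r\}$. Otherwise, giving weight $1$ to their edges and weight $0$ to the rest would make $\Delta_r^{ab}=\pm1$, although $C$ is faithful. By Menger's theorem, a single vertex $v$ meets every path from $\{\mathsf{x}_a,\mathsf{x}_b\}$ to $\{\mathsf{y}_0,\mathsf{y}_r\}$. Similarly, a vertex $v'$ meets every path from $\{\mathsf{x}_c,\mathsf{x}_d\}$ to $\{\mathsf{y}_0,\mathsf{y}_r\}$. In $T$, where we count a vertex as its own ancestor, $v$ is an ancestor of $\mathsf{x}_a$ and $\mathsf{x}_b$, and $v'$ is an ancestor of $\mathsf{x}_c$ and $\mathsf{x}_d$.

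Suppose that the two paths of the quartet in $T$ share a vertex $w$. Then $v$ and $v'$ are both ancestors of $w$. By symmetry we may assume that $v'$ is an ancestor of $v$, and that $w$ is an ancestor of $\mathsf{x}_c$. So $T$ contains a directed path $\Pi$ from $\mathsf{x}_c$ to $v$.

We claim that $v'$ meets every path $\Pi'$ from $\mathsf{x}_a$ to $\{\mathsf{y}_0,\mathsf{y}_r\}$. The path $\Pi'$ passes through $v$, so this is clear if $v'=v$. Otherwise $v'$ does not lie on $\Pi$. Following $\Pi$ and then the part of $\Pi'$ after $v$ gives a path from $\mathsf{x}_c$ to $\{\mathsf{y}_0,\mathsf{y}_r\}$. It must contain $v'$, so $v'$ lies on $\Pi'$.

All paths from $\{\mathsf{x}_a,\mathsf{x}_c\}$ to $\{\mathsf{y}_0,\mathsf{y}_r\}$ therefore pass through $v'$. The corresponding $2\times2$ submatrix of every path matrix has rank at most one. This contradicts
\[
\Delta_r^{ac}(f_\xi)=\theta_a\theta_c(\beta_r-\alpha_r)\ne0 . \qedhere
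\]
\end{proof}

\section{Hardness for Bilinear Forms and for Few Variables}

We now prove Theorems~\ref{thm:bilinear} and~\ref{thm:few}. The first step is a converse to Lemma~\ref{lem:tree}: a tree gives a circuit with exactly $\delta-1$ additions.

\begin{lemma}\label{lem:upper}
Suppose that the quartets are compatible and that $\xi$ has integer coordinates. Then $f_\xi$ can be computed from the monomials $X_i$ and $Y_r$ with $\delta-1$ sum gates and $m+1$ product gates, using integer scalars.
\end{lemma}

\begin{proof}
Take a rooted binary tree that displays the quartets. With $n-1$ sum gates we compute, for every internal vertex $v$, the sum $g_v$ of the terms $\theta_iX_i$ over the leaves $i$ below $v$. Write $\ell_r=\sum_iA_{r,i}X_i$. The root computes $\ell_0$.

Let $ab|cd$ be the $r$-th quartet. Let $v$ be the lowest common ancestor of $a$ and $b$, and let $v'$ be that of $c$ and $d$. Put $U=\theta_aX_a+\theta_bX_b$ and $U'=\theta_cX_c+\theta_dX_d$. The path between $c$ and $d$ avoids $v$, so either both or neither of $c,d$ lie below $v$. The same holds for $a,b$ and $v'$. Modulo the $n-4$ monomials $X_i$ with $i\notin\{a,b,c,d\}$, we thus have
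\[
g_v\equiv U+\epsilon U',\qquad g_{v'}\equiv \epsilon'U+U',\qquad \epsilon,\epsilon'\in\{0,1\}.
\]
If $\epsilon=\epsilon'=1$ then $v=v'$, which is impossible. So $\epsilon\epsilon'=0$, and $\ell_r$ is an integer combination of $g_v$, $g_{v'}$ and those $n-4$ monomials. Computing it takes $n-3$ sum gates.

Finally, $f_\xi=\sum_rY_r\ell_r$ takes $m+1$ product gates and $m$ more sum gates. The number of sum gates is $(n-1)+m(n-3)+m=\delta-1$.
\end{proof}

To control the total size, we must keep a circuit from trading multiplications for additions. The usual rank bound does this.

\begin{lemma}\label{lem:hessian}
If $C$ has $M$ product gates and $f\in V_C$, then the Hessian matrix of $f$ at the origin has rank at most $2M$.
\end{lemma}

\begin{proof}
Evaluate all derivatives at the origin. By the product rule and induction, the Hessian of every gate is a linear combination of the $M$ matrices $\nabla u\,\nabla v^{T}+\nabla v\,\nabla u^{T}$, where $u,v$ are the children of a product gate. Each of these has rank at most two. The resulting rank condition is closed, so it holds on $V_C$.
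\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bilinear}]
Use Theorem~\ref{thm:steel} to turn $\varphi$ into a set of quartets that is compatible exactly when $\varphi$ is satisfiable. Let the $X_i$ and $Y_r$ be distinct variables, and let $s=\delta+m$.

Let $Q$ be given by Lemma~\ref{lem:equation}. Let $H(\xi)$ be the minor of $A$ on $m+1$ columns that occur in no quartet. Its entries are distinct parameters, so
\[
Q^*=Q\cdot H\cdot\prod_{r=1}^m(\alpha_r-\beta_r)
\]
is a non-zero polynomial of degree $2^{O(s^2)}$. Choose the coordinates of $\xi$ independently and uniformly from $\{1,\dots,2^b\}$, for a large enough $b=O(s^2)$, and output $f_\xi$ and $s$. This takes polynomial time, as $Q^*$ is used only in the analysis. By the Schwartz--Zippel lemma, $Q^*(\xi)\neq0$ with probability at least $9/10$.

If the quartets are compatible, Lemma~\ref{lem:upper} gives a circuit of size $s$. Conversely, suppose that $Q^*(\xi)\ne0$ and that $f_\xi\in V_C$ for a skeleton $C$ with at most $s$ gates. The matrix $A$ has rank $m+1$, so the Hessian of $f_\xi$ has rank $2(m+1)$. By Lemma~\ref{lem:hessian}, $C$ has at least $m+1$ product gates, and hence at most $\delta-1$ sum gates. It is faithful by Lemma~\ref{lem:equation}, and the quartets are compatible by Lemma~\ref{lem:tree}.
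\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
We use the same quartets with different monomials. Recall that $m<n$, and note that the two sums $i+i'$ and $i^2+i'^2$ determine the multiset $\{i,i'\}$.

For the multilinear format, let $k=\lceil\log_2(n+1)\rceil$. Let $X_i$ be the monomial in $3k$ variables whose exponent vector is the binary expansion of $i$ followed by that of $i^2$. Define $Y_r$ in the same way, in $3k$ other variables, and put $N=2^{6k}$.

For the univariate format, let $e(i)=i+(2n+1)i^2$, and put
\[
X_i=x^{e(i)},\qquad Y_r=x^{(2e(n)+1)e(r)},\qquad N=(2e(n)+2)e(n)+1 .
\]

In both formats, the product $Y_rX_iY_{r'}X_{i'}$ determines the two sums for $i,i'$ and the two sums for $r,r'$. So the monomials are separated. Moreover $N=\Theta(n^6)$.

Apply Lemma~\ref{lem:equation} with $s=\lceil N^c\rceil$. Choose $\xi$ as in the previous proof, and output $f_\xi$ and $a=\delta-1$. Each $X_i$ and $Y_r$ can be computed with $O(\log n)$ product gates. If the quartets are compatible, Lemma~\ref{lem:upper} therefore gives a circuit with $a$ sum gates and $O(n^2)\le N$ gates in all. If they are not compatible and $Q^*(\xi)\ne0$, then Lemmas~\ref{lem:equation} and~\ref{lem:tree} show that $f_\xi\notin V_C$ for every skeleton $C$ with at most $s$ gates and at most $a$ sum gates.
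\end{proof}

\begin{remark}
Converting a circuit into a plain one preserves the number of additions and at most triples the size. So Theorem~\ref{thm:few} holds for plain circuits too.
\end{remark}

\section{A Deterministic Reduction}\label{sec:plain}

In this section we prove Theorem~\ref{thm:plain}, over an arbitrary field. We again compare the number of additions with a dimension. Variables now play the role of the random coefficients, and the equations become linear relations among exponent vectors.

Let $G$ be a simple graph with at least one edge, and let $\vc(G)$ be the size of its smallest vertex cover. Introduce \emph{base variables} $x_v,y_v$ for each vertex $v$ and $w_e$ for each edge $e$. For an edge $e=\{u,v\}$, take the six monomials
\[
w_e,\quad w_ex_u,\quad w_ex_uy_u,\quad w_ex_v,\quad w_ex_vy_v,\quad w_ex_uy_ux_vy_v .
\]
Let $\mathcal{M}$ be the set of all these monomials and let $t=|\mathcal{M}|$. With a new variable $z_\mu$ for each $\mu\in\mathcal{M}$, put
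\[
F_G=\sum_{\mu\in\mathcal{M}}z_\mu\,\mu .
\]

\begin{lemma}\label{lem:exact}
The circuit complexity of $F_G$ is exactly $2t-1+\vc(G)$, both with scalars and for plain circuits.
\end{lemma}

\begin{proof}
For the upper bound, compute $p_u=x_uy_u$ for every $u$ in a minimum vertex cover. If $u$ covers $e=\{u,v\}$, the six terms of $e$ have the form
\[
w_e\Big(z_1+x_u(z_2+y_uz_3)+x_v\big(z_4+y_v(z_5+p_uz_6)\big)\Big),
\]
which takes six multiplications and five additions. Summing over the edges gives a plain circuit of the stated size.

For the lower bound, consider a circuit for $F_G$, with scalars, that has $a$ sum gates and $M$ product gates. We will find a vertex cover of size at most $(a-t+1)+(M-t)$.

\medskip\noindent\emph{A grading.}
Let $b$ be the number of base variables. Give each node a vector in $\Q^{b+t}$: a leaf gets its exponent vector, a product gate gets the sum of the vectors of its children, and a sum gate gets the vector of its first child. Let $K$ be spanned by the differences between the vectors of the two children of each sum gate. Let the \emph{weight} of a monomial be the image of its exponent vector in $\Gamma=\Q^{b+t}/K$. By induction, every gate is \emph{homogeneous}, meaning that all its monomials have the same weight.

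In particular, all the monomials $z_\mu\mu$ have a common weight $\zeta$. So $\Gamma$ is spanned by $\zeta$ and the weights of the base variables. From these vectors choose a basis, including $\zeta$ if $\zeta\ne0$. Let $B$ be the set of base variables that are not chosen, and call the other base variables \emph{surviving}. Since $\dim\Gamma\ge b+t-a$, we have
\[
|B|\le a-t+1 .
\]
Distinct monomials in the surviving variables have distinct weights, and no non-constant one has weight $\zeta$.

\medskip\noindent\emph{Substitution.}
From now on we keep only the list of products. Each has two homogeneous factors, which lie in the span of $1$, the variables and the earlier products. The output lies in the span of $1$, the variables and all the products.

Call $\mu\in\mathcal{M}$, and also $z_\mu$, \emph{affected} if $\mu$ contains a variable from $B$. Let $t_1$ be the number of affected monomials, and let $F_0$ be the sum of the unaffected terms of $F_G$. We eliminate the affected variables one at a time. Throughout, the output has the form $F_0+\sum h_\mu\mu$, with the sum over affected $\mu$. Here $h_\mu$ is a linear form in the remaining affected variables plus a polynomial free of them, and $h_\mu=z_\mu$ if $z_\mu$ remains.

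If an affected variable remains, its coefficient in the output is not constant. So some product has a factor that depends on an affected variable. In the first such product, this factor is a non-zero linear form in the affected variables, plus a linear combination of $1$, other variables and earlier products, none of which depends on affected variables. Set the factor to zero by solving for one affected variable, and substitute the solution everywhere. This removes the product and preserves the form of the output. It also preserves homogeneity, since the factor was homogeneous.

After $t_1$ steps, set the variables of $B$ to zero. We are left with a computation of $F_0$ that has at most $M-t_1$ products, all with homogeneous factors.

\medskip\noindent\emph{Labels.}
Let $\omega$ be a monomial of degree at least two that occurs in the output or in a factor. It occurs in some product. In the earliest such product, $\omega$ splits into two non-constant monomials, one from each factor. For every unaffected $\mu$, split $z_\mu\mu$ repeatedly in this way until only variables are left.

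If a monomial $\rho$ in the base variables is split at some product, label that product $\rho$. If a monomial is split into $z_\mu\rho'$ and $\rho''$, label the product $\mu/\rho'$. In the first case, both factors have the weights of non-constant monomials in the surviving variables. In the second case one factor does, while the other has weight $\zeta$ minus the weight of the label. The latter is never the weight of a non-constant monomial in the surviving variables. Hence the weights of the two factors determine both the case and the label, and each product receives at most one label.

Every unaffected $\mu$ is a label, given at the step where $z_\mu$ is split off alone. So at most $(M-t_1)-(t-t_1)=M-t$ labels lie outside $\mathcal{M}$.

\medskip\noindent\emph{The cover.}
Let $e=\{u,v\}$ be an edge for which $\mu=w_ex_uy_ux_vy_v$ is unaffected. Consider the step that splits some $z_\mu\rho$ into $z_\mu$ and $\rho$. If $\rho\ne\mu$, then $\mu/\rho$ is the label given at the preceding step, and $\rho$ is a variable or a label. If $\rho=\mu$, then $\mu$ itself is split further. Either way, $\mu$ is a product of two non-constant monomials, each of which is a variable or a label.

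If the one without $w_e$ has degree at least two, it is a label outside $\mathcal{M}$. Otherwise the other one has degree four, and is a label outside $\mathcal{M}$. This label contains a variable of $u$ or $v$, and no variable of any other vertex.

For each label outside $\mathcal{M}$, pick a vertex that has a variable in it, if there is one. Also pick $v$ for each $x_v$ or $y_v$ in $B$, and an endpoint of $e$ for each $w_e$ in $B$. The chosen vertices cover every edge. Hence $\vc(G)\le(M-t)+(a-t+1)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plain}]
There is an $\eta>0$ such that it is $\NP$-hard to approximate $\vc(G)$ within a factor $1+\eta$ on $3$-regular graphs \cite{CC06}. The full coefficient list of $F_G$ can be written in polynomial time, since $F_G$ has degree six. A $3$-regular graph has at most $3\,\vc(G)$ edges, so $t\le18\,\vc(G)$. By Lemma~\ref{lem:exact}, the complexity of $F_G$ is at most $37\,\vc(G)$. Approximating it within a factor $1+\eta/37$ and subtracting $2t-1$ therefore approximates $\vc(G)$ within a factor $1+\eta$.
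\end{proof}

\begin{thebibliography}{BGKMS23}

\bibitem[BCS97]{BCS97}
Peter B\"urgisser, Michael Clausen, and M.~Amin Shokrollahi.
\newblock {\em Algebraic Complexity Theory}. Springer, 1997.

\bibitem[BDSS24]{BDSS24}
Omkar Baraskar, Agrim Dewan, Chandan Saha, and Pulkit Sinha.
\newblock NP-hardness of testing equivalence to sparse polynomials and to constant-support polynomials.
\newblock arXiv:2410.12251, 2024.

\bibitem[BGKMS23]{BGKMS23}
Tatiana Belova, Alexander Golovnev, Alexander~S. Kulikov, Ivan Mihajlin, and Denil Sharipov.
\newblock Polynomial formulations as a barrier for reduction-based hardness proofs.
\newblock In {\em SODA}, 2023. arXiv:2205.07709.

\bibitem[BMP13]{BMP13}
Joan Boyar, Philip Matthews, and Ren\'e Peralta.
\newblock Logic minimization techniques with applications to cryptology.
\newblock {\em J. Cryptology}, 26(2):280--312, 2013.

\bibitem[BS83]{BS83}
Walter Baur and Volker Strassen.
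\newblock The complexity of partial derivatives.
\newblock {\em Theoret. Comput. Sci.}, 22:317--330, 1983.

\bibitem[CC06]{CC06}
Miroslav Chleb\'ik and Janka Chleb\'ikov\'a.
\newblock Complexity of approximating bounded variants of optimization problems.
\newblock {\em Theoret. Comput. Sci.}, 354(3):320--338, 2006.

\bibitem[DLS81]{DLS81}
Peter Downey, Benton Leong, and Ravi Sethi.
\newblock Computing sequences with addition chains.
\newblock {\em SIAM J. Comput.}, 10(3):638--646, 1981.

\bibitem[H{\aa}s90]{Has90}
Johan H{\aa}stad.
\newblock Tensor rank is NP-complete.
\newblock {\em J. Algorithms}, 11(4):644--654, 1990.

\bibitem[Hir22]{Hir22}
Shuichi Hirahara.
\newblock NP-hardness of learning programs and partial MCSP.
\newblock In {\em FOCS}, pages 968--979, 2022.

\bibitem[ILO20]{ILO20}
Rahul Ilango, Bruno Loff, and Igor~C. Oliveira.
\newblock NP-hardness of circuit minimization for multi-output functions.
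\newblock In {\em CCC}, 2020.

\bibitem[KC00]{KC00}
Valentine Kabanets and Jin-Yi Cai.
\newblock Circuit minimization problem.
\newblock In {\em STOC}, pages 73--79, 2000.

\bibitem[KK77]{KK77}
David~G. Kirkpatrick and Zvi~M. Kedem.
\newblock Addition requirements for rational functions.
\newblock {\em SIAM J. Comput.}, 6(1):188--199, 1977.

\bibitem[KV20]{KV20}
Mrinal Kumar and Ben~Lee Volk.
\newblock A polynomial degree bound on equations for non-rigid matrices and small linear circuits.
\newblock arXiv preprint, March 2020.

\bibitem[Pan66]{Pan66}
Victor~Ya. Pan.
\newblock Methods of computing values of polynomials.
\newblock {\em Russian Math. Surveys}, 21(1):105--136, 1966.

\bibitem[Sch76]{Sch76}
Claus-Peter Schnorr.
\newblock A lower bound on the number of additions in monotone computations.
\newblock {\em Theoret. Comput. Sci.}, 2(3):305--315, 1976.

\bibitem[Shi16]{Shi16}
Yaroslav Shitov.
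\newblock How hard is the tensor rank?
\newblock arXiv:1611.01559, 2016.

\bibitem[STD10]{STD10}
Seth Sullivant, Kelli Talaska, and Jan Draisma.
\newblock Trek separation for Gaussian graphical models.
\newblock {\em Ann. Statist.}, 38(3):1665--1685, 2010.

\bibitem[Ste92]{Ste92}
Michael Steel.
\newblock The complexity of reconstructing trees from qualitative characters and subtrees.
\newblock {\em J. Classification}, 9:91--116, 1992.

\bibitem[Str74]{Str74}
Volker Strassen.
\newblock Polynomials with rational coefficients which are hard to compute.
\newblock {\em SIAM J. Comput.}, 3(2):128--149, 1974.

\end{thebibliography}

\end{document}
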